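\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bbB}{\mathbb{B}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\bip}[1]{\big\langle #1\big\rangle}
\newcommand{\norm}[1]{\|#1\|}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
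\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Fusion products in chiral conformal field theory:\\ beyond the rational case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every conformal net has an associated unitary vertex operator algebra $V$.
We prove that the braided tensor category of all representations of the net, under Connes fusion, is equivalent to a category of unitary $V$-modules whose tensor product, associator and braiding are defined by vertex operators.
We do not assume rationality, cofiniteness or finite index, and the conformal Hamiltonian may have continuous spectrum.
The fusion product of two modules is the completion of their algebraic tensor product for an explicit series, the transport form, which we show to be convergent and positive.
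The main analytic result is the boundedness of pair of pants operators labelled by arbitrary representations.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and context}

A unitary chiral conformal field theory can be described by its fields, which form a unitary vertex operator algebra (VOA), or by its local observables, which form a conformal net.
Each description has its own representations and its own way of multiplying them.
For VOAs the product is governed by intertwining operators, and for conformal nets it is Connes fusion.
Showing that these products agree has been a central problem since Wassermann's work on loop groups \cite{Wa98}.

The relationship between the algebras themselves is now well understood in one direction.
Carpi, Kawahigashi, Longo and Weiner \cite{CKLW18} constructed nets from smeared fields.
Tener \cite{Ten19} constructed nets, representations and local intertwiners from bounded insertions of vertex operators into partially thin annuli.
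Henriques and Tener then proved that every conformal net arises from a unitary VOA \cite{HT25,HT26a}, that this VOA satisfies the analytic hypotheses of both constructions \cite{HT26b}, and that the vacuum sector carries a functorial field theory in genus zero \cite{HT26a}.

The general theorems on fusion products assume rationality.
After work on large families of models by Gui \cite{Gui21,Gui20} and Tener \cite{Ten24}, a braided tensor equivalence for all strongly rational unitary VOAs was obtained in \cite{OAI26}.
The Virasoro algebra at $c>1$ shows what changes outside this class.
Apart from the vacuum, none of its irreducible unitary modules is $C_1$-cofinite, so the tensor categories of \cite{HLZ,Hua25} do not contain them.
Their fusion products are expected to be direct integrals, which are not modules in the usual sense.
Connes fusion is known in special non-rational cases, such as the Heisenberg net \cite{Mar26}.

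A program for the general case was proposed in \cite{Ten24}, building on \cite{Wa98,Gui19}.
The fusion product of unitary modules $M$ and $N$ should be the completion of $M\otimes N$ for a certain \emph{transport form}, conjectured to be always positive.
That article derives positivity results from the existence of net representations, and it identifies the completion with the Hilbert space of Connes fusion when the completion comes from an ordinary module.
It leaves open whether this identification respects the action of the net.

In this article we carry out the comparison, including associativity and braiding, for every conformal net and all of its representations.

\subsection{Hilbert modules and the transport form}

Let $\cA$ be a conformal net and let $V$ be its VOA.
To allow continuous spectrum, we replace finite sums of $L_0$-eigenvectors by vectors of bounded energy.
A \emph{Hilbert $V$-module} is a separable Hilbert space $H_M$ with a positive energy representation of the M\"obius covering group, together with a unitary action $Y_M$ of $V$ on the subspace $M$ of bounded energy vectors (see Section \ref{sec: modules}).
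For $s>0$ put $\norm{m}_s=\norm{s^{-L_0}m}$.
We call $M$ \emph{bounded} if for every $0<r<1$ there are $s,C>0$ such that
\begin{equation}\label{eq: bounded module}
|\ip{Y_M(v,1)m,m'}|\le C\,\norm{v}_s\norm{m}_r\norm{m'}_r \qquad (v\in V,\ m,m'\in M).
\end{equation}
Let $\Mod(V)$ be the category of bounded Hilbert modules and bounded module maps.
Its definition makes no reference to $\cA$.

For real $z$ with $2^{-1/2}<z<1$, put $m_z=e^{zL_1}(1-z^2)^{-L_0}m$.
The \emph{transport form} on the algebraic tensor product $M\otimes N$ is the series
\begin{equation}\label{eq: transport}
\ip{m\otimes n,\,m'\otimes n'}_z=\sum_v (1-z^2)^{\Delta_v}\,\ip{m_z,Y_M(v,-z)m'_z}\,\ip{Y_N(v,z)n,n'},
\end{equation}
where $v$ runs over a homogeneous orthonormal basis of $V$ and $\Delta_v$ is its weight.
This is the four-point conformal block in which $m$ and $m'$ fuse to the vacuum module.
Up to notation, it is the form of \cite{Ten24} written out in a basis of $V$.

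\subsection{Main results}

Write $\Rep(\cA)$ for the category of all representations of $\cA$ on separable Hilbert spaces.

\begin{thmalpha}\label{thm: A}
The bounded energy vectors of a representation of $\cA$ form a bounded Hilbert $V$-module, and this defines an equivalence of categories $\Rep(\cA)\to\Mod(V)$.
\end{thmalpha}

We write $M\boxtimes N$ for the module of bounded energy vectors in the Connes fusion $H_M\boxtimes H_N$.
The next theorem computes it from $M$ and $N$.

\begin{thmalpha}\label{thm: B}
For $M,N\in\Mod(V)$ there is a natural intertwining operator $\cY=\cY_{M,N}$ of type $\binom{M\boxtimes N}{M\ N}$ with the following properties.
\begin{enumerate}
\item For $0<r<|z|<1$ there is $s>0$ such that $m\otimes n\mapsto\cY(s^{L_0}m,z)r^{L_0}n$ extends to a bounded operator $H_M\otimes H_N\to H_M\boxtimes H_N$ with dense range.
\item For $2^{-1/2}<z<1$ the series \eqref{eq: transport} converges absolutely, and
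\[
\ip{m\otimes n,\,m'\otimes n'}_z=\ip{\cY(m,z)n,\cY(m',z)n'}.
\]
Thus the transport form is positive semidefinite, and its completion is $H_M\boxtimes H_N$.
\item Let $K$ be any Hilbert module and fix $z$ as in (2).
Then $T\mapsto T\cY$ is a bijection from the bounded module maps $M\boxtimes N\to K$ onto the intertwining operators $\cZ$ of type $\binom{K}{M\ N}$ that satisfy, for some $C$ and all finite sums,
\[
\Big\|\sum_i\cZ(m_i,z)n_i\Big\|^2\le C\,\Big\langle\sum_i m_i\otimes n_i,\sum_i m_i\otimes n_i\Big\rangle_z .
\]
\end{enumerate}
\end{thmalpha}

The associator and the braiding are given by the rules of Huang, Lepowsky and Zhang.

\begin{thmalpha}\label{thm: C}
The braiding $\bbB_{N,M}:H_N\boxtimes H_M\to H_M\boxtimes H_N$ and the associator $\mathfrak a:(H_M\boxtimes H_N)\boxtimes H_K\to H_M\boxtimes(H_N\boxtimes H_K)$ of $\Rep(\cA)$ are the unique bounded module maps such that
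\begin{align}
\bbB_{N,M}\,\cY(n,z)m&=e^{zL_{-1}}\cY(m,e^{i\pi}z)n,\label{eq: skew}\\
\bip{\cY(m,z_1)\cY(n,z_2)k,\,\mathfrak a w}&=\bip{\cY\big(\cY(m,z_1-z_2)n,z_2\big)k,\,w}\label{eq: assoc}
\end{align}
for all vectors of bounded energy and all $z_1>z_2>z_1-z_2>0$.
In particular both sides of \eqref{eq: assoc} converge.
Hence completion for the transport form, together with the rules \eqref{eq: skew} and \eqref{eq: assoc}, makes $\Mod(V)$ into a braided tensor category, and $\Rep(\cA)\to\Mod(V)$ is a unitary equivalence of braided tensor categories.
\end{thmalpha}

We do not prove that every unitary VOA comes from a conformal net, or that every unitary module satisfies \eqref{eq: bounded module}.
By Theorem \ref{thm: A}, that inequality describes exactly the modules which have a Connes fusion to compare with.

The proof runs in the opposite direction to most earlier work, which starts from known intertwining operators and makes bounded operators out of them.
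Here a vector $\xi$ localized near $1\in S^1$ already defines a bounded operator $L(\xi)$ into the Connes fusion, and we regard $L(\xi)$ as the insertion at the point $1$ of the state $e^{-L_{-1}}\xi$.
The task is to show that $L(\xi)$ depends continuously on this state.
For the vacuum sector, continuity follows from bounded localized vertex operators and local normality.
For a general sector we apply the vacuum case to $L(\xi')^*L(\xi)$, after separating the two factors by analytic continuation.

Several ideas are borrowed.
Point fields were obtained from bounded observables in \cite{FJ96,Bos05}, and the relation between modular operators and $r^{L_0}$ behind Lemma \ref{lem: states} is that of \cite{BDL07}.
Moving a bound for a partially thin annulus to another representation by local normality is from \cite[\S5.1]{Ten19}.
Computing Connes fusion from $L(\xi')^*L(\xi)$ is Wassermann's method \cite{Wa98}.

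\subsection{Structure of the article}

Section \ref{sec: prelim} states the results we use.
In Section \ref{sec: insertions} we define insertion operators and bound those coming from the vacuum sector, and in Section \ref{sec: general} we bound those coming from an arbitrary sector.
Section \ref{sec: locality} establishes locality and associativity.
In Section \ref{sec: equivalence} we integrate bounded modules and prove the main theorems.
Section \ref{sec: examples} gives applications.

\section{Preliminaries}\label{sec: prelim}

\subsection{Positive energy representations}

Let $G$ be the universal cover of the M\"obius group of the unit disc $\bbD$, and let $U$ be a unitary representation of $G$ on $H$ with $L_0\ge0$.
Inner products are linear in the first variable.
Let $P_E$ be the spectral projection of $L_0$ for $[0,E]$.
The vectors of \emph{bounded energy} are those in $\bigcup_E P_EH$, and they pair with the projective limit $\widehat H=\varprojlim P_EH$.
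The operators $e^{bL_{-1}}$ and $z^{L_0}$ act on $\widehat H$, where a logarithm of $z$ is always understood.
For $s>0$ put
\[
H^s=\{u\in\widehat H:\norm u_s:=\norm{s^{-L_0}u}<\infty\}.
\]
These Hilbert spaces increase with $s$, we have $H^1=H$, and $H^s$ is dual to $H^{1/s}$.

For a M\"obius transformation $g(\zeta)=\alpha+\beta\zeta/(1-\gamma\zeta)$ of the sphere and a choice of $\log\beta$, put $\Pi(g)=e^{\alpha L_{-1}}\beta^{L_0}e^{\gamma L_1}$.
We use the standard holomorphic extension of $U$ to the semigroup of M\"obius maps of $\bbD$ into itself \cite{Ols81,Ner90}.
After rescaling, it says that $\Pi(g)$ is a contraction $H^r\to H^R$ whenever $g(r\bbD)\subset R\bbD$.
It depends holomorphically on $g$ where the closed disc is mapped inside, it is multiplicative, and it agrees with $U$ on $G$.

\subsection{Conformal nets and Connes fusion}

Let $\cA$ be a local diffeomorphism covariant conformal net, with vacuum Hilbert space $H_0$ and vacuum vector $\Omega$.
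Every separable representation $(H,\pi)$ carries a canonical positive energy representation $U$ of the centrally extended diffeomorphism group.
It implements covariance, and $U(\gamma)=\pi_I(U(\gamma))$ for $\gamma$ supported in $I$; see \cite[\S2.2]{Ten19}.
We write $L_n$ and $T(f)$ for its generators.

An open interval $I\subset\bbR$ of length less than $2\pi$ determines an interval of $S^1$, again denoted $I$, with complementary interval $I'$.
Put $I_\delta=(-\delta,\delta)$ and $H(I)=\Hom_{\cA(I')}(H_0,H)\Omega$.
By \cite[\S\S2--3]{Gui21}, Connes fusion makes $\Rep(\cA)$ a braided tensor category with unitary associator and braiding.
Each $\xi\in H(I)$ determines bounded operators $L(\xi)=L(\xi,I):K\to H\boxtimes K$, for all $K\in\Rep(\cA)$, with the following properties.
\begin{enumerate}
\item[(F1)] $L(\xi)$ is linear in $\xi$, natural in $H$ and $K$, and unchanged when $I$ is enlarged.
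For $K=H_0$ it is the $\cA(I')$-intertwiner taking $\Omega$ to $\xi$.
For $x\in\cA(I)$ we have $L(x\Omega)=\pi_I(x)$.
\item[(F2)] For $\xi,\xi'\in H(I)$ we have $L(\xi')^*L(\xi)=\pi_I(x)$ on $K$, where $x\in\cA(I)$ is the same product on $H_0$.
\item[(F3)] $U(g)L(\xi,I)U(g)^*=L(U(g)\xi,gI)$ for $g\in G$.
\item[(F4)] If $\xi\in H(I)$, $\eta\in K(J)$ and $0<\theta-\theta'<2\pi$ for all $\theta\in I$ and $\theta'\in J$, then $L(\xi)L(\eta)=(\bbB_{K,H}\boxtimes1)L(\eta)L(\xi)$.
\item[(F5)] $H(I)$ is dense in $H$, and $L(H(I))K$ spans a dense subspace of $H\boxtimes K$.
\end{enumerate}
We suppress associators and unit isomorphisms.

\subsection{The vertex operator algebra of a conformal net}

\begin{Theorem}[Henriques--Tener]\label{thm: HT}
The bounded energy vectors of $H_0$ form a simple unitary VOA $V$ with conformal vector $\nu=L_{-2}\Omega$.
It satisfies polynomial energy bounds, and its smeared fields with support in $I$ are affiliated with $\cA(I)$.
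It has bounded localized vertex operators in the sense of \cite{Ten19}.
\end{Theorem}

See \cite[Thm.~A]{HT25}, \cite[Thm.~B]{HT26a} and \cite[Thm.~5.11, Rem.~1.7]{HT26b}.
We write $\pr_p$ for the projection onto the weight space $V_p$.

We need the last assertion for just one family of annuli.
For a smooth function $\rho$ on $S^1$ with no negative Fourier modes, put $L(\rho)=\sum_{n\ge0}\hat\rho(n)L_n$.
In any representation $L(\rho)$ preserves the range of $P_E$.
By \cite{GW85},
\begin{equation}\label{eq: GW}
\norm{L(\rho)P_E}\le\kappa(E+1),
\end{equation}
where $\kappa$ depends only on the central charge and the numbers $|\hat\rho(n)|$.
So $e^{tL(\rho)}$ is defined on vectors of bounded energy for all real $t$.

\begin{Proposition}\label{prop: annulus}
There is such a function $\rho$ with the following property.
For every sufficiently small $t>0$, after rotating $\rho$, there are an interval $J$ and a diffeomorphism $\gamma$ with $\gamma(1)\in J$ such that:
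\begin{enumerate}
\item $A_K=e^{-tL(\rho)}$ is bounded in every representation $K$.
Writing $A$ for this operator on $H_0$, we have $U(\gamma)A\in\cA(J)$ and $\pi_J(U(\gamma)A)=U(\gamma)A_K$.
\item For some $s>0$, the map $v\otimes k\mapsto A^*Y(s^{L_0}v,1)Ak$ extends to a bounded operator $H_0\otimes H_0\to H_0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By \cite[\S3.4]{Ten19} there is a non-trivial semigroup $\varphi_t$ of univalent self-maps of $\bbD$, with generator $\rho$, which for small $t$ maps an interval $J'$ into $S^1$.
It is shown there that (1) holds in the irreducible representations of the Virasoro net, with $\gamma\circ\varphi_t=\mathrm{id}$ on $J'$.
The general case follows by direct integral decomposition \cite[\S\S2.2, 3.1]{Ten19}.
The closed Jordan domain $\varphi_t(\overline\bbD)$ omits a point of $S^1$, which we rotate to $1$.
Then $\gamma(1)\in J$, and $1$ lies in the interior of the pair of annuli $(A^*,A)$.
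So (2) is an instance of the bounded insertions of \cite[\S4.3]{Ten19}, which are part of the definition of bounded localized vertex operators.
\end{proof}

\subsection{Hilbert modules and intertwining operators}\label{sec: modules}

A \emph{Hilbert module} is a separable positive energy representation $H_M$ of $G$ whose space $M$ of bounded energy vectors is a weak $V$-module, with invariant inner product and with $\nu_{(j+1)}=L_j$ for $j=0,\pm1$.
Each mode $v_{(j)}$ has an adjoint on $M$, so it is bounded on each $P_EH_M$.
It therefore shifts the spectral subspaces of $L_0$ by $\Delta_v-j-1$, and the matrix coefficients of $Y_M(v,z)$ are Laurent polynomials.
A \emph{bounded module map} is a bounded operator that commutes with $e^{i\theta L_0}$ and with all modes.

An \emph{intertwining operator} of type $\binom{K}{M\ N}$ is a bilinear family $\cZ(m,z)n\in\widehat{H_K}$, weakly holomorphic in $\log z$, such that
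\[
\cZ(m,z)=z^{L_0}\cZ(z^{-L_0}m,1)z^{-L_0},\qquad \partial_z\cZ(m,z)=\cZ(L_{-1}m,z),
\]
and such that the Jacobi identity holds.
The latter means that for $v\in V$ and $w\in K$ the series
\begin{equation}\label{eq: Jacobi}
\ip{Y_K(v,y)\cZ(m,z)n,w},\quad \ip{\cZ(m,z)Y_N(v,y)n,w},\quad \ip{\cZ(Y_M(v,y-z)m,z)n,w}
\end{equation}
are the expansions at $y=\infty$, $0$ and $z$ of one rational function of $y$ with no other poles.
For finite direct sums of simple unitary modules these are the usual notions.

\section{Insertion operators}\label{sec: insertions}

\subsection{The state of a localized vector}

For a vector $\xi$ in a representation $H$, define its \emph{state} to be
\[
[\xi]=e^{-L_{-1}}\xi\in\widehat H .
\]
We call $\xi$ \emph{$(s,\delta)$-regular} if $\xi\in H(I_\delta)$ and $[\xi]\in H^s$.

\begin{Lemma}\label{lem: states}
\leavevmode
\begin{enumerate}
\item For all $s,\delta>0$ with $\delta<\pi$, the $(s,\delta)$-regular vectors are dense in $H$, and their states are dense in $H^s$.
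\item If $\delta\le1/2$ and $x\in\cA(I_\delta)$, then $\norm{[x\Omega]}_{2\delta}^2\le\norm{x\Omega}\,\norm{x^*\Omega}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\Lambda=L_1+L_{-1}$ and let $c_t$ be the flow of $(1+\zeta^2)\partial_\zeta$.
Then $c:=c_{\pi/4}$ is the map $\zeta\mapsto(1+\zeta)/(1-\zeta)$.
For imaginary $t$, the maps $c_t$ are the dilations of the half circle $I=I_{\pi/2}$, and they are implemented by $e^{t\Lambda}$.
For $0<\lambda<1$, the map $d_\lambda(\zeta)=c(\lambda c^{-1}(\zeta))$ preserves $\bbD$ and takes $I$ to $I_{2\arctan\lambda}$.

Let $\xi$ be in the domain of $e^{-\pi\Lambda/4}$ and put $\psi=e^{-\pi\Lambda/4}\xi$.
For $0\le\operatorname{Re}t\le\pi/4$, the set $c_t(\overline\bbD)$ avoids the pole $(\lambda+1)/(\lambda-1)$ of $d_\lambda$.
Hence $t\mapsto\Pi(d_\lambda c_t)e^{-t\Lambda}\xi$ is a continuous function on this strip with values in some $H^R$, holomorphic inside.
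It equals $U(d_\lambda)\xi$ for imaginary $t$, so it is constant.
Taking $t=\pi/4$ gives
\begin{equation}\label{eq: state formula}
[U(d_\lambda)\xi]=\Pi(h_\lambda)\psi,\qquad h_\lambda(\zeta)=\frac{2\lambda\zeta}{1-\lambda\zeta}.
\end{equation}

For (1), choose $\lambda$ so small that $d_\lambda(I)\subset I_\delta$ and $h_\lambda(\bbD)\subset s\bbD$.
Take $\xi=e^{-\Lambda^2}\xi_0$ with $\xi_0\in H(I)$.
This is a Gaussian average of dilates of $\xi_0$, so it lies in $H(I)$ by (F3).
As $\xi_0$ varies, both $\xi$ and $\psi$ range over dense subspaces of $H$.
The bounded operator $\Pi(h_\lambda)=(2\lambda)^{L_0}e^{\lambda L_1}:H\to H^s$ maps the bounded energy vectors onto themselves, so it has dense range.
This proves (1).

For (2), take $\lambda=\tan(\delta/2)$, so that $h_\lambda(\bbD)\subset2\delta\bbD$.
Write $x\Omega=U(d_\lambda)x'\Omega$ with $x'\in\cA(I)$.
By the Bisognano--Wichmann theorem \cite{BGL93}, $e^{-\pi\Lambda}$ is the modular operator of $(\cA(I),\Omega)$.
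Thus $\norm{e^{-\pi\Lambda/4}x'\Omega}^2\le\norm{x'\Omega}\norm{x'^*\Omega}$, and \eqref{eq: state formula} applies.
\end{proof}

\subsection{Bounded insertions}

\begin{Definition}\label{def: insertions}
A representation $H_M$ has \emph{bounded insertions} if for every $0<r<1$ there are $s,\delta,C>0$ such that
\begin{equation}\label{eq: insertions}
\norm{r^{L_0}L(\xi)r^{L_0}}\le C\norm{[\xi]}_s
\end{equation}
on every representation $H_K$, for every $(s,\delta)$-regular $\xi\in H_M$.
\end{Definition}

Suppose this holds.
By Lemma \ref{lem: states}(1), the rule $\cY([\xi],1)=L(\xi)$ extends by continuity to a bounded bilinear map $H_M^s\times H_K^r\to(H_M\boxtimes H_K)^{1/r}$.
The same lemma shows that different choices of $r,s,\delta$ give compatible extensions.
Define
\begin{equation}\label{eq: homogeneity}
\cY(u,z)=z^{L_0}\cY(z^{-L_0}u,1)z^{-L_0}.
\end{equation}
For any compact set of $z$ with $r<|z|<R$ there is then an $s>0$ such that
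\begin{equation}\label{eq: scale bound}
\cY(\cdot,z):H_M^s\times H_K^r\to(H_M\boxtimes H_K)^R
\end{equation}
is bounded and holomorphic in $\log z$.
A vector of bounded energy lies in every $H^s$.
So for such vectors, $\cY(m,z)k$ lies in the Hilbert space when $|z|<1$, and products $\cY(m,z_1)\cY(n,z_2)k$ converge when $|z_1|>|z_2|$.
By (F1), $\cY$ is natural in both representations and $\cY(m,z)\Omega=e^{zL_{-1}}m$.

\begin{Lemma}\label{lem: covariance}
If $H_M$ has bounded insertions, then for $j=0,\pm1$
\[
[L_j,\cY(m,z)]=\sum_{i=0}^{j+1}\binom{j+1}{i}z^{j+1-i}\cY(L_{i-1}m,z),\qquad \partial_z\cY(m,z)=\cY(L_{-1}m,z).
\]
\end{Lemma}

\begin{proof}
Take $r=1/2$ in Definition \ref{def: insertions}, and let $t(\zeta)=\zeta+1$.
If $\xi$ is $(s/2,\delta/2)$-regular and $g\in G$ is close to the identity, then $U(g)\xi$ is $(s,\delta)$-regular with state $\Pi(t^{-1}gt)[\xi]$.
By (F3) and continuity,
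\begin{equation}\label{eq: real covariance}
\bip{\cY(\Pi(t^{-1}gt)u,1)U(g)k,\,U(g)w}=\ip{\cY(u,1)k,w}
\end{equation}
for $u\in H_M^{s/2}$ and $k,w$ of bounded energy.
Differentiating at $g=1$ gives $[L_j,\cY(m,1)]=\cY(e^{-L_{-1}}L_je^{L_{-1}}m,1)$.
This is the first formula at $z=1$, and \eqref{eq: homogeneity} gives the rest.
\end{proof}

We will use the integrated forms of these relations (compare \cite[\S5.2]{FHL93}), which follow by differentiating in the parameter.
The first is \emph{translation covariance}: the quantity
\begin{equation}\label{eq: translation}
\bip{\cY(u,z+b)e^{bL_{-1}}\chi,\,e^{-\bar bL_1}w}
\end{equation}
is constant along any path of $b$ on which \eqref{eq: scale bound} defines it, and likewise for a product of two insertions.
The second is that, for small $b$,
\begin{equation}\label{eq: L1}
e^{bL_1}\cY(u,z)=\cY\Big(e^{b(1-bz)L_1}(1-bz)^{-2L_0}u,\frac{z}{1-bz}\Big)e^{bL_1}.
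\end{equation}

\subsection{Insertions from the vacuum sector}

\begin{Lemma}\label{lem: vacuum expansion}
If $\delta<1/2$, $x\in\cA(I_\delta)$ and $k,k'\in V$, then $\ip{xk,k'}=\sum_p\ip{Y(\pr_p[x\Omega],1)k,k'}$.
\end{Lemma}

\begin{proof}
By the energy bounds, $Y(k,y)$ maps $H_0^r$ to $H_0^R$ when $r<|y|<R$.
They also show that the holomorphic functions
\[
\ip{xY(k,y)\Omega,k'}\quad(|y|<1),\qquad \ip{Y(k,y)x\Omega,k'}\quad(|y|>1)
\]
grow at most polynomially towards $S^1$.
Smeared fields supported in $I_\delta'$ commute with $x$, so these functions have the same distributional boundary values on $I'_\delta$.
They therefore form one holomorphic function on the complement of the closed arc $\overline{I_\delta}$.
For large $|y|$ this function equals $\ip{Y(k,y-1)[x\Omega],e^{L_1}k'}$, which by Lemma \ref{lem: states}(2) is holomorphic for $|y-1|>2\delta$.
Evaluate at $y=0$ and use the skew-symmetry $e^{L_{-1}}Y(k,-1)v=Y(v,1)k$.
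\end{proof}

\begin{Proposition}\label{prop: vacuum insertions}
The vacuum representation has bounded insertions.
\end{Proposition}

\begin{proof}
Fix $r<1$, and choose $t$ in Proposition \ref{prop: annulus} with $e^{t\kappa}r<1$.
By \eqref{eq: GW}, in every representation $K$ we have $r^{L_0}=A_K\,e^{tL(\rho)}r^{L_0}$ and
\begin{equation}\label{eq: factor}
\norm{e^{tL(\rho)}r^{L_0}}\le\sum_{E=0}^\infty e^{t\kappa(E+2)}r^E<\infty .
\end{equation}
It is therefore enough to bound $A_K^*\pi(x)A_K$.
Take $s$ from Proposition \ref{prop: annulus}(2), and choose $\delta<\min(s,1)/2$ with $\gamma(I_\delta)\subset J$.
For $x\in\cA(I_\delta)$, the operator
\[
A^*xA=(U(\gamma)A)^*\,\big(U(\gamma)xU(\gamma)^*\big)\,(U(\gamma)A)
\]
lies in $\cA(J)$, and its image under $\pi_J$ is $A_K^*\pi(x)A_K$.
Hence $\norm{A_K^*\pi(x)A_K}\le\norm{A^*xA}$.
Since $A$ preserves $V$, Lemma \ref{lem: vacuum expansion} and Proposition \ref{prop: annulus}(2) give $\norm{A^*xA}\le C\norm{[x\Omega]}_s$.
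\end{proof}

We write $Y_K$ for the resulting insertion operator on $H_K$.
On $H_0$ it is $Y$, by Lemma \ref{lem: vacuum expansion}.
It satisfies $Y_K(\Omega,z)=1$, and it is single-valued in $z$ because $e^{2\pi iL_0}$ commutes with $\pi(x)$.

\begin{Lemma}\label{lem: creation}
There are $s,\delta>0$ such that, for every representation $H_M$, every $(s,\delta)$-regular $\xi\in H_M$ and every $v\in V$,
\[
L(\xi)v=e^{L_{-1}}Y_M(v,-1)[\xi].
\]
\end{Lemma}

\begin{proof}
Let $x\in\cA(I_\delta)$, put $u=[x\Omega]$, and let $w$ have bounded energy.
For $y$ near the segment $[-2,-1/2]$ consider
\[
f_-(y)=\ip{L(\xi)y^{L_0}x\Omega,w}\quad(|y|\le1),\qquad f_+(y)=\ip{y^{L_0}\pi(x)y^{-L_0}\xi,w}\quad(|y|\ge1).
\]
These functions are continuous, and holomorphic off $S^1$.
They agree on $S^1$ near $-1$ by (F1), so they form one holomorphic function.
Near $y=-2$, translation covariance gives
\[
f_+(y)=\ip{Y_M(y^{L_0}u,y)\xi,w}=\ip{Y_M(y^{L_0}u,y-1)[\xi],e^{L_1}w}.
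\]
If $s$ and $\delta$ are small, the last expression is holomorphic near the whole segment and continuous in $u\in H_0^{2\delta}$.
So near $y=-1/2$ it equals $f_-(y)=\ip{L(\xi)e^{yL_{-1}}y^{L_0}u,w}$, which is also continuous in $u$.
By Lemma \ref{lem: states}(1) we may replace $y^{L_0}u$ by any $v\in V$:
\[
\ip{L(\xi)e^{yL_{-1}}v,w}=\ip{Y_M(v,y-1)[\xi],e^{L_1}w}.
\]
Both sides are holomorphic near $[-1/2,0]$, and we set $y=0$.
\end{proof}

\section{Bounded insertions for arbitrary representations}\label{sec: general}

\subsection{Fusing two insertions to the vacuum}

Let $H_M$ be any representation and let $\xi,\xi'\in H_M(I_\eta)$.
For $\im\tau\ge0$ define
\[
S(\tau)=e^{-L_{-1}}e^{-i\tau L_0}L(\xi')^*e^{i\tau L_0}\xi\in\widehat{H_0}.
\]
For real $\tau$ with $|\tau|\le\eta$, properties (F2) and (F3) show that $S(\tau)=[x_\tau\Omega]$, where
\[
x_\tau=L(e^{-i\tau L_0}\xi')^*L(\xi)\in\cA(I_{2\eta}).
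\]
We need two estimates for $S$.
The first holds down to the real axis, but its constant involves the operator norms of $L(\xi)$ and $L(\xi')$.
The second holds only away from the real axis, but it involves only the states.

\begin{Lemma}\label{lem: S holomorphic}
Suppose that $\eta\le1/4$ and $4\sqrt\eta<s_0$.
Then $S$ is a continuous $H_0^{s_0}$-valued function on the half disc $\{|\tau|\le\eta/4,\ \im\tau\ge0\}$, holomorphic in its interior.
\end{Lemma}

\begin{proof}
Let $B=\norm{L(\xi)}\norm{L(\xi')}$.
Each component $\pr_pS(\tau)$ is continuous for $\im\tau\ge0$ and holomorphic for $\im\tau>0$.
For $\im\tau\le1$, the operator $e^{-L_{-1}}e^{-i\tau L_0}$ is a contraction $H_0\to H_0^4$, so $\norm{\pr_pS(\tau)}\le4^pB$.
For $\tau\in[-\eta,\eta]$, Lemma \ref{lem: states}(2) gives $\norm{\pr_pS(\tau)}\le(4\eta)^pB$.
In the upper half disc of radius $\eta$, the diameter has harmonic measure at least $1/2$ at every point with $|\tau|\le\eta/4$.
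At such points the two constants theorem gives $\norm{\pr_pS(\tau)}\le(4\sqrt\eta)^pB$.
So $\sum_p\pr_pS$ converges uniformly in $H_0^{s_0}$.
\end{proof}

Let $s_1$ and $C_1$ be the constants of Proposition \ref{prop: vacuum insertions} for $r=1/2$.
For $0<q<1$, put $a=1-q$ and let $s\le a/3$.
For $m,m'\in H_M^s$ define $S_q(m,m')\in\widehat{H_0}$ by
\begin{equation}\label{eq: Sq}
\ip{S_q(m,m'),v}=\Big\langle e^{L_1}(q/a)^{L_0}m,\ Y_M\big((a/q)^{L_0}v,-1\big)\,e^{qL_1}a^{-L_0}m'\Big\rangle .
\end{equation}
The operators $e^{L_1}$ and $e^{qL_1}$ are contractions $H^{1/3}\to H^{1/2}$.
Thus \eqref{eq: Sq} is defined, and
\begin{equation}\label{eq: Sq bound}
\norm{\pr_pS_q(m,m')}\le C_1\Big(\frac{a}{qs_1}\Big)^p\norm m_s\norm{m'}_s .
\end{equation}

\begin{Lemma}\label{lem: S formula}
Let $\xi$ and $\xi'$ be $(s,\delta)$-regular, where $s\le a/3$ and $s,\delta$ are small enough for Lemma \ref{lem: creation}.
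If $\tau$ is imaginary and $e^{i\tau}=q$, then $S(\tau)=S_q([\xi],[\xi'])$.
\end{Lemma}

\begin{proof}
Put $m'=[\xi']$.
First let $q$ be small.
Multiplicativity of $\Pi$ gives $e^{qL_1}e^{L_{-1}}=e^{L_{-1}/a}a^{-2L_0}e^{(q/a)L_1}$, and \eqref{eq: L1} gives
\[
e^{(q/a)L_1}Y_M(e^{-qL_1}v,-1)=Y_M(a^{2L_0}v,-a)e^{(q/a)L_1}.
\]
Combining these with Lemma \ref{lem: creation} and \eqref{eq: homogeneity}, we obtain for $m$ of bounded energy
\begin{equation}\label{eq: conjugation}
\bip{e^{qL_{-1}}m,\,L(\xi')e^{-qL_1}v}=\bip{e^{L_1}a^{-L_0}m,\ Y_M(a^{L_0}v,-1)e^{qL_1}a^{-L_0}m'}.
\end{equation}
Both sides are real analytic in $q$ for $0\le q\le1-3s$, so the identity holds on that range.
Both sides are continuous in $m\in H_M^s$, so it holds for these $m$ too.
Finally,
\[
S(\tau)=q^{-L_0}e^{-qL_{-1}}L(\xi')^*e^{qL_{-1}}q^{L_0}[\xi].
\]
Applying \eqref{eq: conjugation} with $m=q^{L_0}[\xi]$, and with $q^{-L_0}v$ in place of $v$, gives \eqref{eq: Sq}.
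\end{proof}

\subsection{The main estimate}

\begin{Theorem}\label{thm: estimate}
Every representation $H_M$ has bounded insertions.
For all $q<1$ sufficiently close to $1$, every representation $H_K$, and all $m,m',k,k'$ of bounded energy,
\begin{equation}\label{eq: gram}
\bip{q^{L_0/2}\cY(m,1)k,\ q^{L_0/2}\cY(m',1)k'}=\bip{Y_K(S_q(m,m'),1)k,\ q^{L_0}k'} .
\end{equation}
\end{Theorem}

\begin{proof}
Fix $r<1$, and let $s_0,\delta_0,C_0$ be the constants of Proposition \ref{prop: vacuum insertions} for $r$.
Choose $\eta$ as in Lemma \ref{lem: S holomorphic} with $2\eta\le\delta_0$ and $4\eta\le s_0$.
Let $\xi,\xi'\in H_M(I_\eta)$.
For real $\tau$ with $|\tau|\le\eta$, (F2) and (F3) give
\[
e^{-i\tau L_0}L(\xi')^*e^{i\tau L_0}L(\xi)=\pi(x_\tau)=Y_K(S(\tau),1)
\]
on $H_K$.
Therefore
\begin{equation}\label{eq: key}
\bip{e^{i\tau L_0}L(\xi)k,\,L(\xi')k'}=\bip{e^{i\tau L_0}Y_K(S(\tau),1)k,\,k'}.
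\end{equation}
The left side is holomorphic in the upper half plane and continuous up to the real axis.
By Lemma \ref{lem: S holomorphic}, the right side has the same properties on the half disc of radius $\eta/4$.
Hence \eqref{eq: key} holds throughout that half disc.

Now choose $q<1$ with $q>\max(e^{-\eta/4},r^2)$ and $a/(qs_1)<s_0/2$.
Choose $s$ and $\delta\le\eta$ as in Lemma \ref{lem: S formula}, and let $\xi$ and $\xi'$ be $(s,\delta)$-regular.
Taking $e^{i\tau}=q$ in \eqref{eq: key} gives \eqref{eq: gram} for $m=[\xi]$ and $m'=[\xi']$, with $L(\xi)$ and $L(\xi')$ in place of the insertion operators.
For $\xi'=\xi$ and $k'=k$, the bound \eqref{eq: Sq bound} yields
\[
\norm{r^{L_0}L(\xi)k}^2\le\norm{q^{L_0/2}L(\xi)k}^2\le C_0\norm{S_q([\xi],[\xi])}_{s_0}\norm k_r^2\le2C_0C_1\norm{[\xi]}_s^2\norm k_r^2 .
\]
This is \eqref{eq: insertions}.
For each admissible $q$, both sides of \eqref{eq: gram} are now continuous in $m,m'\in H_M^s$ when $s$ is small.
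So \eqref{eq: gram} follows from Lemma \ref{lem: states}(1).
\end{proof}

\begin{Proposition}\label{prop: dense}
For $0<|z|<1$, the vectors $\cY(m,z)k$ with $m$ and $k$ of bounded energy span a dense subspace of $H_M\boxtimes H_K$.
\end{Proposition}

\begin{proof}
Suppose that $\chi$ is orthogonal to them.
Since $\partial_z\cY(m,z)=\cY(L_{-1}m,z)$, the same is true for every $z$ in the punctured disc.
By continuity, $\chi$ is orthogonal to $z^{L_0}L(\xi)z^{-L_0}k$ for $z$ near $1/2$ and all $(s,\delta)$-regular $\xi$, provided $s$ and $\delta$ are small.
Continuing analytically and letting $z\to1$, we find that $\chi\perp L(\xi)H_K$.
If $\eta$ is localized in a disjoint interval, then by (F4) the vector $L(\xi)\eta$ depends continuously on $\xi$ in the norm of $H_M$.
So Lemma \ref{lem: states}(1) and (F5) give $\chi=0$.
\end{proof}

\begin{Proposition}\label{prop: tensor}
After decreasing $s$, the map \eqref{eq: scale bound} is bounded on the Hilbert space tensor product $H_M^s\otimes H_K^r$.
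\end{Proposition}

\begin{proof}
We first check that $\dim V_p$ grows at most exponentially.
Since $A\Omega=\Omega$, Proposition \ref{prop: annulus}(2) and \eqref{eq: factor} show that $v\otimes k\mapsto\ip{Y(s^{L_0}v,1)r^{L_0}k,\Omega}$ is bounded on $H_0\otimes H_0$ for suitable $s$ and $r$.
On the quasi-primary vectors of weight $p$, this functional is $\pm(sr)^p$ times a pairing that identifies orthonormal bases.
So the dimension of that space is $O((sr)^{-2p})$, and the claim follows.

By rescaling it suffices to treat $z=1$ and $R=1/r$.
Expand the right side of \eqref{eq: gram} in a homogeneous orthonormal basis of $V$.
The term of a basis vector of weight $p$ is the tensor product of a form on $H_M^s$ of norm at most $C_1(a/qs_1)^p$ and a form on $H_K^r$ of norm at most $C_0s_0^{-p}$.
The sum of the products of these norms converges when $q$ is close enough to $1$.
\end{proof}

\section{Locality and associativity}\label{sec: locality}

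In this section $m,n,k,w$ are vectors of bounded energy in arbitrary representations.

\subsection{Braiding}

\begin{Proposition}\label{prop: locality}
The functions
\begin{align*}
&\ip{\cY(m,z_1)\cY(n,z_2)k,w}&&(|z_1|>|z_2|),\\
&\ip{(\bbB_{N,M}\boxtimes1)\cY(n,z_2)\cY(m,z_1)k,w}&&(|z_2|>|z_1|)
\end{align*}
are analytic continuations of each other across the set where $|z_1|=|z_2|$ and $0<\arg z_1-\arg z_2<2\pi$.
\end{Proposition}

\begin{proof}
Fix a point $(z_1^0,z_2^0)$ of this set.
By \eqref{eq: homogeneity} we may assume that $|z_1^0|=|z_2^0|=1$.
Put $b=(z_1^0-z_2^0)/10$, so that $|z_1^0+b|>|z_2^0+b|>|b|$.
For $u_1\in H_M^s$ and $u_2\in H_N^s$ consider
\[
F_b(z_1,z_2)=\bip{\cY(z_1^{L_0}u_1,z_1+b)\,\cY(z_2^{L_0}u_2,z_2+b)\,e^{bL_{-1}}k,\ e^{-\bar bL_1}w}.
\]
Choose a small ball $\mathcal N$ about the given point, in logarithmic coordinates, and then choose $s$ small.
By \eqref{eq: scale bound}, $F_b$ is holomorphic on $\mathcal N$ and continuous in $(u_1,u_2)$.
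By translation covariance, $F_b=F_0$ on a non-empty open subset of $\mathcal N\cap\{|z_1|>|z_2|\}$.
Define $F'_{-b}$ in the same way from the product in the opposite order, including $\bbB_{N,M}\boxtimes1$.

Suppose that $u_i=[\xi_i]$, where the $\xi_i$ are $(s,\delta)$-regular and $\delta$ is small.
Then
\[
F_0=\bip{z_1^{L_0}L(\xi_1)(z_2/z_1)^{L_0}L(\xi_2)z_2^{-L_0}k,\,w}
\]
is holomorphic for $|z_1|>|z_2|$ and continuous for $|z_1|\ge|z_2|$.
So it agrees with $F_b$ on all of $\mathcal N\cap\{|z_1|\ge|z_2|\}$, and similarly for $F'_0$ and $F'_{-b}$.
By (F3) and (F4), $F_0=F'_0$ on $\mathcal N\cap\{|z_1|=|z_2|\}$.
Hence $F_b=F'_{-b}$ on $\mathcal N$.

By density this holds for all $u_1$ and $u_2$.
Taking $u_1=z_1^{-L_0}m$ and $u_2=z_2^{-L_0}n$ at each point of $\mathcal N$ gives the required continuation.
\end{proof}

\begin{Corollary}\label{cor: skew}
Equation \eqref{eq: skew} holds.
\end{Corollary}

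\begin{proof}
Take $k=\Omega$.
By translation covariance the two functions are
\[
\ip{e^{z_2L_{-1}}\cY(m,z_1-z_2)n,w}\quad\text{and}\quad\ip{e^{z_1L_{-1}}\bbB_{N,M}\cY(n,z_2-z_1)m,w}.
\]
At $z_1=e^{i\theta}$ and $z_2=1$ with $0<\theta<2\pi$, the arguments of $z_1-z_2$ and $z_2-z_1$ are $(\theta+\pi)/2$ and $(\theta-\pi)/2$.
Put $z=z_2-z_1$.
\end{proof}

By \eqref{eq: skew} and \eqref{eq: scale bound}, the functional $m\mapsto\ip{\cY(m,z)n,w}$ is bounded on $H_M^r$ for every $r<|z|$.
This defines the right side of \eqref{eq: assoc} as a convergent sum over spectral subspaces.
It is holomorphic on $0<|z_1-z_2|<|z_2|$, on the logarithmic cover.

\subsection{Associativity and the Jacobi identity}

\begin{Proposition}\label{prop: assoc}
Equation \eqref{eq: assoc} holds.
\end{Proposition}

\begin{proof}
Fix $z_2>0$, put $z_2'=e^{-i\pi}z_2$, and let $z_1$ vary in $(z_2,\infty)$.
The left side of \eqref{eq: assoc} is analytic on this interval.
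By \eqref{eq: skew}, $\cY(n,z_2)k=e^{z_2L_{-1}}\bbB_{K,N}\cY(k,z_2')n$.
So for $z_1>2z_2$, translation covariance and naturality show that the left side equals
\[
\bip{(1\boxtimes\bbB_{K,N})\,\cY(m,z_1-z_2)\cY(k,z_2')n,\ e^{z_2L_1}w}.
\]
By Proposition \ref{prop: locality}, its continuation to $z_2<z_1<2z_2$ is
\[
\bip{(1\boxtimes\bbB_{K,N})(\bbB_{K,M}\boxtimes1)\,\cY(k,z_2')\cY(m,z_1-z_2)n,\ e^{z_2L_1}w}.
\]
By the hexagon axiom, the two braidings compose to $\bbB_{K,M\boxtimes N}$.
A second use of \eqref{eq: skew} turns this expression into the right side of \eqref{eq: assoc}.
\end{proof}

\begin{Proposition}\label{prop: module}
For every representation $H_K$, the operator $Y_K$ makes $K$ into a bounded Hilbert module.
Every $\cY_{M,N}$ is an intertwining operator.
\end{Proposition}

\begin{proof}
Let $v\in V$ be homogeneous.
Since $Y_K(v,y)$ is single-valued, it has Laurent coefficients $v_{(j)}$.
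By \eqref{eq: homogeneity} they shift the spectral subspaces of $L_0$ by $\Delta_v-j-1$.
So they preserve $K$, and each $k\in K$ is annihilated by $v_{(j)}$ for large $j$.

Apply Proposition \ref{prop: locality} with the vacuum as the first representation.
For $\cZ=\cY_{M,N}$, the first two series in \eqref{eq: Jacobi} are then expansions of one function of $y$ that is holomorphic on $\bbC\setminus\{0,z\}$.
By Proposition \ref{prop: assoc} and \eqref{eq: homogeneity}, the third series is its Laurent expansion at $z$.
All three singularities are poles, so the Jacobi identity holds.
The special case $\cY=Y_K$ says that $K$ is a weak module.
The bound \eqref{eq: bounded module} is Proposition \ref{prop: vacuum insertions}.

We next check invariance of the inner product.
Let $\Theta$ be the PCT involution of $V$ and put $u^*=e^{L_1}(-1)^{L_0}\Theta u$.
This defines a continuous map $H_0^s\to H_0^{2s}$ for $s\le1/2$.
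Unitarity of $V$ says that $Y(u,1)^*=Y(u^*,1)$ as sesquilinear forms.
Applying this to $\Omega$ gives $[x^*\Omega]=[x\Omega]^*$ for $x\in\cA(I_\delta)$ and small $\delta$.
Since $\pi(x)^*=\pi(x^*)$, density gives $Y_K(u,1)^*=Y_K(u^*,1)$.
With \eqref{eq: homogeneity}, this is invariance.

It remains to identify the modes of $\nu$.
Let $f$ be real, smooth and supported in $I_\delta$.
Let $x_j\in\cA(I_\delta)$ be the spectral truncation of the self-adjoint operator $T(f)$ to $[-j,j]$.
By Lemma \ref{lem: states}(2), the states $[x_j\Omega]$ converge in $H_0^{2\delta}$ to
\[
[T(f)\Omega]=\int f(\theta)e^{2i\theta}e^{(e^{i\theta}-1)L_{-1}}\nu\,\frac{d\theta}{2\pi}.
\]
By the derivative property,
\begin{equation}\label{eq: smeared}
\lim_{j\to\infty}\ip{\pi(x_j)k,k'}=\int f(\theta)e^{2i\theta}\ip{Y_K(\nu,e^{i\theta})k,k'}\,\frac{d\theta}{2\pi}.
\end{equation}
The operators $\pi(x_j)$ are the truncations of $T(f)$ on $H_K$, whose domain contains $K$.
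So the left side is $\ip{T(f)k,k'}$, and therefore $\nu_{(j+1)}=L_j$ for all $j$.
\end{proof}

The last argument applies to any smeared field whose domain contains $K$, using its polar decomposition.
So when $L_0$ has finite-dimensional spectral subspaces, $K$ is the module of \cite[Thm.~C]{HT25}.

\section{The equivalence of categories}\label{sec: equivalence}

\subsection{From bounded modules to representations}

\begin{Proposition}\label{prop: integrate}
Every bounded Hilbert module $M$ comes from a representation of $\cA$.
\end{Proposition}

\begin{proof}
Let $s_0$ be the constant in \eqref{eq: bounded module} for $r=1/2$.
For small $\delta$ and $x\in\cA(I_\delta)$, define a linear map from $M$ to $\widehat{H_M}$ by
\[
\pi(x)=Y_M([x\Omega],1).
\]

\emph{Step 1: $\pi$ is a $*$-representation of $\cA(I_\delta)$.}
Let $v,v'\in V$ and $1/2<q<1$.
By invariance there is $v''\in V$ with $q^{-L_0}Y(v',1)^*q^{L_0}=Y(v'',1/q)$, both on $V$ and on $M$.
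The computation in Lemma \ref{lem: S formula}, with $Y(v',1)$ in place of $L(\xi')$, shows that
\[
S_q(v,v')=e^{-L_{-1}}Y(v'',1/q)e^{L_{-1}}v=Y(v'',1/q-1)v .
\]
The associativity of $Y_M$ therefore reads
\begin{equation}\label{eq: module gram}
\bip{q^{L_0/2}Y_M(v,1)k,\ q^{L_0/2}Y_M(v',1)k}=\bip{Y_M(S_q(v,v'),1)k,\ q^{L_0}k}.
\end{equation}

Choose $\eta$ as in Lemma \ref{lem: S holomorphic}.
Choose a compact interval $Q\subset(e^{-\eta/4},1)$ with non-empty interior, on which $(1-q)/(qs_1)<s_0/2$.
By \eqref{eq: bounded module} and \eqref{eq: Sq bound}, there is $s>0$ such that both sides of \eqref{eq: module gram} are continuous in $v,v'\in H_0^s$ for all $q\in Q$.
If $\delta$ is small, we may thus take $v=v'=[x\Omega]$.
Let $S$ be the function of Section \ref{sec: general} for $\xi=\xi'=x\Omega$.
Let $\mu$ be the spectral measure of $L_0$ in $\pi(x)k\in\widehat{H_M}$, which is positive and finite on bounded sets.
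By Lemma \ref{lem: S formula},
\[
\int e^{i\tau E}\,d\mu(E)=\bip{e^{i\tau L_0}Y_M(S(\tau),1)k,\,k}
\]
for imaginary $\tau$ with $e^{i\tau}\in Q$.

The right side is holomorphic in the half disc of Lemma \ref{lem: S holomorphic} and continuous at $\tau=0$.
By Landau's theorem, the Laplace transform of a positive measure is singular at its abscissa of convergence.
So the integral converges, and the identity holds, for all small $\im\tau>0$.
Letting $\tau\to0$ and using $S(0)=[x^*x\Omega]$, we find that $\pi(x)k\in H_M$ and
\[
\norm{\pi(x)k}^2=\ip{\pi(x^*x)k,k}.
\]
Since $\pi(1)=1$ and $\norm x^2-x^*x$ is a square, it follows that $\norm{\pi(x)}\le\norm x$.
Polarization now shows that $\pi$ is a $*$-homomorphism.
It is normal, because $x\mapsto[x\Omega]$ is weakly continuous.

\emph{Step 2: extension to all intervals.}
The formulas of Lemma \ref{lem: covariance} hold for $Y_M$ by the module axioms, and they integrate to \eqref{eq: real covariance}.
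Put $I_0=I_{\delta/2}$.
Then
\begin{equation}\label{eq: pi covariance}
U(g)\pi(x)U(g)^*=\pi(U(g)xU(g)^*)\qquad(x\in\cA(I_0))
\end{equation}
for $g$ in a fixed neighbourhood of the identity.
The M\"obius maps $g$ with $gI_0\subset I_0$ form a path connected set containing the identity, so by small steps \eqref{eq: pi covariance} holds for all of them.
The choice of lift does not matter, because $e^{2\pi iL_0}$ commutes with all modes.
Hence $\pi_{gI_0}(x)=U(g)\pi(U(g)^*xU(g))U(g)^*$ is well defined and compatible with inclusions of intervals.
This defines a representation of $\cA$.

\emph{Step 3: its module is $M$.}
Let $L_0^\pi$ be the canonical rotation generator of $\pi$.
Let $f$ be real and supported in $I_0$, let $x_j$ be as in \eqref{eq: smeared}, and let $k\in M$.
By Lemma \ref{lem: states}(2),
\[
\norm{\pi(x_j)k}^2=\ip{\pi(x_j^2)k,k}\le C_k\norm{T(f)^2\Omega}.
\]
So $k$ lies in the domain of $\pi(T(f))$, and the argument for \eqref{eq: smeared} shows that $\pi(T(f))k$ is the smeared field of $\nu$ applied to $k$.
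By rotation, the same is true for every arc of this length.

Choose a partition of unity $f_1,\dots,f_n$ by functions supported in such arcs.
Then $\sum_i\pi(T(f_i))$ agrees with $L_0$ on $M$, and with $L_0^\pi$ on a core for $L_0^\pi$.
Each summand is self-adjoint, so $L_0^\pi$ extends $L_0|_M$.
Since $M$ is a core for $L_0$, we conclude that $L_0^\pi=L_0$.
The two module structures on $M$ now agree on the states $[x\Omega]$, and hence everywhere by continuity.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm: A}]
The functor is defined by Proposition \ref{prop: module} and naturality, and it is essentially surjective by Proposition \ref{prop: integrate}.
It is the identity on underlying operators, so it is faithful.
Let $T$ be a bounded module map.
By continuity it intertwines the forms $Y(u,1)$ for $u\in H_0^s$ and small $s$.
So it intertwines the operators $\pi(x)$ for $x\in\cA(I_\delta)$ and small $\delta$.
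It also commutes with rotations, and the algebras of arcs of any fixed length generate the net \cite{FJ96}.
Hence $T$ is a morphism of representations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B}]
The operator $\cY$ is an intertwining operator by Proposition \ref{prop: module}.
Part (1) is Propositions \ref{prop: dense} and \ref{prop: tensor}.

For (2), put $q=z^2$ in \eqref{eq: gram} and apply $z^{-L_0}$ to each of the four vectors.
By \eqref{eq: homogeneity} and \eqref{eq: Sq}, the result is
\[
\ip{\cY(m,z)n,\cY(m',z)n'}=\sum_v(1-z^2)^{\Delta_v}\ip{m_z,Y_M(v,-z)m_z'}\ip{Y_N(v,z)n,n'}
\]
for $z$ close to $1$.
By the remark after Corollary \ref{cor: skew}, each of the two matrix coefficients on the right, as a functional of $v\in V_p$, has norm $O(r^{-p})$ for every $r<z$.
By the Cauchy--Schwarz inequality, the terms of weight $p$ contribute $O\big((1-z^2)^pr^{-2p}\big)$ in absolute value.
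So the series converges absolutely when $1-z^2<z^2$.
The same estimate holds locally uniformly for the holomorphic extensions of its terms to nearby complex $z$.
Both sides are therefore analytic on $(2^{-1/2},1)$, and they agree there.
Proposition \ref{prop: dense} identifies the completion.

For (3), $T\cY$ satisfies the inequality by (2), and it determines $T$ by Proposition \ref{prop: dense}.
Conversely, given $\cZ$, part (2) provides a bounded operator $T$ with $T\cY(m,z)n=\cZ(m,z)n$ at the chosen $z$.
The derivative property extends this equality to the whole punctured disc, and homogeneity then shows that $T$ commutes with $e^{i\theta L_0}$.
Both $\cY$ and $\cZ$ satisfy the commutator formula
\[
v_{(j)}\cZ(m,z)n=\cZ(m,z)v_{(j)}n+\sum_{i\ge0}\binom ji z^{j-i}\cZ(v_{(i)}m,z)n,
\]
in which the sum is finite.
So $T$ commutes with $v_{(j)}$ on the vectors $P_E\cY(m,z)n$.
These span a dense subspace of the range of $P_E$, on which $v_{(j)}$ is bounded.
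Hence $T$ is a module map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: C}]
The two formulas are Corollary \ref{cor: skew} and Proposition \ref{prop: assoc}.
The first determines $\bbB$ by Proposition \ref{prop: dense}.
Applying that proposition twice, after rescaling, shows that no non-zero vector of bounded energy is orthogonal to all products $\cY(m,z_1)\cY(n,z_2)k$.
So the second formula determines $\mathfrak a$.

By Theorem \ref{thm: B}, the completion of $M\otimes N$ has exactly one Hilbert module structure for which $m\otimes n$ is the value at $z$ of an intertwining operator, and with this structure it is $M\boxtimes N$.
The unit isomorphisms are determined by $\cY_{V,M}=Y_M$ and $\cY_{M,V}(m,z)\Omega=e^{zL_{-1}}m$.
Thus all of the data defined by vertex operators exist and coincide with the data of $\Rep(\cA)$.
In particular they satisfy the axioms of a braided tensor category.
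\end{proof}

\section{Examples and applications}\label{sec: examples}

\subsection{Transport modules}

Write $\pi^M$ for the representation corresponding to a bounded module $M$.
The following corollary answers the question from \cite{Ten24} recalled in the introduction, for transport modules with finite-dimensional spectral subspaces.

\begin{Corollary}
Let $M$ and $N$ be bounded, and let $K$ be a unitary $V$-module on which the projections $P_E$ have finite rank.
Let $\cZ$ be an intertwining operator of type $\binom K{M\ N}$.
Suppose that for some $z\in(2^{-1/2},1)$ the vectors $\cZ(m,z)n$ span a dense subspace of $H_K$, and that their inner products are given by the transport form.
Then $\pi^K$ exists and is unitarily equivalent to $\pi^M\boxtimes\pi^N$.
\end{Corollary}

\begin{proof}
Theorem \ref{thm: B}(3) gives a unitary module map $M\boxtimes N\to K$.
So $K$ is bounded, and Theorem \ref{thm: A} applies.
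\end{proof}

\subsection{Connes fusion from the vacuum block}

The spectrum of a fusion product can be read from the transport form, whether it is discrete or continuous.

\begin{Corollary}\label{cor: Laplace}
Let $M$ and $N$ be bounded, and let $m\in M$ and $n\in N$ be eigenvectors of $L_0$ with eigenvalues $h_1$ and $h_2$.
There is a unique positive measure $\mu_{m,n}$ on $[0,\infty)$ such that
\[
z^{2h_1+2h_2}\,\ip{m\otimes n,m\otimes n}_z=\int z^{2E}\,d\mu_{m,n}(E)\qquad(2^{-1/2}<z<1).
\]
If $H_M$ and $H_N$ have bases of eigenvectors, then the spectrum of $L_0$ on $H_M\boxtimes H_N$ is the closure of the union of the supports of these measures.
\end{Corollary}

\begin{proof}
We have $\cY(m,z)n=z^{L_0-h_1-h_2}\cY(m,1)n$.
So by Theorem \ref{thm: B}(2) we may take $\mu_{m,n}$ to be the spectral measure of $L_0$ in $\cY(m,1)n$.
It is unique because the Laplace transform is injective.
The last statement follows from Theorem \ref{thm: B}(1).
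\end{proof}

\begin{Example}
For the Heisenberg algebra, let $m$ and $n$ be lowest weight unit vectors of charges $\alpha$ and $\beta$.
The series \eqref{eq: transport} sums to
\[
(1-z^2)^{-\alpha^2}\exp\Big(\alpha\beta\sum_{j\ge1}\frac{(-1)^j}{j}\Big(\frac{1-z^2}{z^2}\Big)^j\Big)=(1-z^2)^{-\alpha^2}z^{2\alpha\beta}.
\]
Thus $\mu_{m,n}$ is carried by $(\alpha+\beta)^2/2+\mathbb Z_{\ge0}$, as expected.
For generic charges the series diverges when $z<2^{-1/2}$, so the range in Theorem \ref{thm: B}(2) cannot be improved.
\end{Example}

\begin{Example}
For the Virasoro algebra at $c>1$, every $L(c,h)$ with $h\ge0$ comes from a representation of the net \cite{Wei17}, so it is bounded.
Theorems \ref{thm: B} and \ref{thm: C} therefore apply to these modules and to all of their iterated fusion products.
For lowest weight vectors, \eqref{eq: transport} is the Virasoro vacuum conformal block.
By Corollary \ref{cor: Laplace}, it is the Laplace transform of a positive measure for all $c>1$ and all $h_1,h_2\ge0$.
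\end{Example}

\end{document}
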